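\documentclass{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}

\title[Weinstock and Hersch for every exponent]{Boundary torsion under balanced loads: the theorems of Weinstock and Hersch for every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary torsional rigidity of a planar set when there is no zero-order term and the load has mean zero and a prescribed distribution. For every distribution we find the sharp lower bound in terms of the perimeter. Among simply connected sets the disk is the only optimizer. Among sets of arbitrary topology the sharp constant is that of the round sphere, which we prove to be optimal among all Riemannian two-spheres of given area. It follows that the eigenvalue inequalities of Weinstock, Hersch and Kokarev extend from $L^2$ to the best Poincar\'e constants in $L^q$, for every $1\le q<\infty$, and to Moser--Trudinger functionals. The main step is a convexity property of the torsional rigidity along approximate geodesics in the space of area forms.
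\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Background}
Throughout the paper, $\Omega\subset\R^2$ is a bounded connected open set with Lipschitz boundary, and $L(\Omega)=\Hone(\partial\Omega)$ is its perimeter.

The inequalities of Saint-Venant and Faber--Krahn are the cases $q=1$ and $q=2$ of a single theorem: at fixed area, the disk is extremal for the best constant of $W^{1,2}_0(\Omega)\hookrightarrow L^q(\Omega)$. Symmetrization proves this for all exponents at once, see \cite{PS}.

Without a Dirichlet condition the picture is much less complete. There are three classical sharp results. Weinstock \cite{We} proved that the first positive Steklov eigenvalue of a simply connected set satisfies
\begin{equation}\label{weinstock}
\sigma_1(\Omega)\,L(\Omega)\le 2\pi .
\end{equation}
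Hersch \cite{He} proved that the first positive Laplace eigenvalue of a Riemannian two-sphere $M$ satisfies
\begin{equation}\label{hersch}
\lambda_1(M)\,|M|\le 8\pi .
\end{equation}
Finally, for planar sets of arbitrary topology Kokarev \cite{Ko} obtained
\begin{equation}\label{kokarev}
\sigma_1(\Omega)\,L(\Omega)\le 8\pi ,
\end{equation}
and Girouard, Karpukhin and Lagac\'e \cite{GKL} showed that this constant is sharp. Later developments include higher dimensional versions \cite{Br,BFNT,Vi} and, very recently, the polygonal Weinstock inequality \cite{CZ}. We refer to \cite{CGGS} for a survey.

All three inequalities concern the exponent $q=2$. Their proofs transplant the coordinate functions of the disk or of the sphere, and use a M\"obius transformation to give them mean zero. This works because the extremals span a linear space whose dimension matches the number of free parameters. For another exponent the extremals are no longer the coordinate functions, and in general they are not explicit. Each rotated copy of an extremal then needs its own centering condition, and a finite dimensional group cannot be expected to meet all of them.

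The case $q=1$ is the natural place to look for a Steklov analogue of the torsional rigidity. Brasco, Gonz\'alez and Ispizua \cite{BGI} proposed the quantity
\begin{equation}\label{BGI}
T(\Omega;\delta)=\sup_{\varphi\in W^{1,2}(\Omega)\setminus\{0\}}
\frac{\left(\int_{\partial\Omega}\varphi\,d\Hone\right)^2}{\int_\Omega|\nabla\varphi|^2\,dx+\delta^2\int_\Omega\varphi^2\,dx},\qquad \delta>0,
\end{equation}
and bounded it from below on smooth simply connected sets by conformal transplantation. This quantity is tied to the \emph{lowest} Steklov eigenvalue of $-\Delta+\delta^2$, whose eigenfunction on a ball is positive and radial. For problems of that kind there has been much recent progress, see \cite{Ci,DSZ,Zh}. As $\delta\to0$, however, $T(\Omega;\delta)$ diverges and that eigenvalue tends to zero. Our aim is to treat the case $\delta=0$, to which \eqref{weinstock} and \eqref{kokarev} belong.

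\subsection{The torsional rigidity under a balanced load}
Replace the boundary integral in \eqref{BGI} by $\int_{\partial\Omega}g\,\varphi\,d\Hone$, for a bounded load $g$. The supremum stays bounded as $\delta\to0$ exactly when $g$ has mean zero. There is no canonical load with this property, so we prescribe only its distribution.

\begin{defn}
A \emph{profile} is a bounded non-increasing function $G:[0,1]\to\R$ with $\int_0^1G\,dt=0$, which is not zero almost everywhere. A function on a finite measure space \emph{has profile $G$} if its law under the normalized measure equals the law of $G$ under Lebesgue measure. We set
\[
T_G(\Omega)=\sup\left\{\Big(\int_{\partial\Omega}g\,\varphi\,d\Hone\Big)^2\,:\ g \text{ has profile } G \text{ on }\partial\Omega,\ \int_\Omega|\nabla\varphi|^2\,dx\le1\right\}.
\]
For a closed Riemannian surface $M$, we define $T_G(M)$ in the same way, with both integrals taken over $M$.
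\end{defn}

The Cauchy--Schwarz inequality gives the P\'olya-type estimates
\begin{equation}\label{polya}
\sigma_1(\Omega)\,T_G(\Omega)\le L(\Omega)\int_0^1G^2\,dt,\qquad
\lambda_1(M)\,T_G(M)\le |M|\int_0^1G^2\,dt .
\end{equation}
More generally, the quantities $T_G$ determine the best Poincar\'e constants
\[
\Lambda_q(\Omega)=\inf_{\varphi}\frac{\int_\Omega|\nabla\varphi|^2\,dx}{\min\limits_{c\in\R}\|\varphi-c\|^2_{L^q(\partial\Omega)}},\qquad
\Lambda_q(M)=\inf_{\varphi}\frac{\int_M|\nabla\varphi|^2\,dA}{\min\limits_{c\in\R}\|\varphi-c\|^2_{L^q(M)}},
\]
for all $1\le q<\infty$, see Proposition \ref{prop:transfer}. Here $\Lambda_2(\Omega)=\sigma_1(\Omega)$ and $\Lambda_2(M)=\lambda_1(M)$.

\subsection{Physical interpretation}
Think of $\Omega$ as a conducting plate, fed by a current of density $g$ through its edge. The potential solves
\[
\left\{\begin{array}{rcll}
-\Delta u&=&0,&\text{in }\Omega,\\
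\langle\nabla u,\nu_\Omega\rangle&=&g,&\text{on }\partial\Omega,
\end{array}\right.
\]
and the dissipated power is $\int_\Omega|\nabla u|^2\,dx$. Thus $T_G(\Omega)$ is the power dissipated by the worst arrangement of a given collection of sources and sinks. On a sphere $M$, we may instead regard $g$ as the vorticity of an ideal fluid. The Euler equations preserve its profile, and $T_G(M)/2$ is the largest kinetic energy compatible with that profile, see \cite{AK,Bu}.

\subsection{Main results: sharp geometric estimates}
To a profile $G$ we associate its cosine coefficients $G_k=\int_0^1G(t)\cos(k\pi t)\,dt$ and the two positive numbers
\[
\mathsf d(G)=\frac1\pi\sum_{k=1}^\infty\frac{G_k^2}{k},\qquad
\mathsf s(G)=\frac1{4\pi}\int_0^1\Big(\int_0^tG\,dr\Big)^2\frac{dt}{t\,(1-t)} .
\]

\begin{thm}[Spheres]\label{thm:sphere}
Let $M$ be the two-sphere with any smooth Riemannian metric. For every profile $G$,
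\[
T_G(M)\ge \mathsf s(G)\,|M|^2 .
\]
Equality holds for round metrics.
\end{thm}

\begin{thm}[Planar sets]\label{thm:plane}
Let $G$ be a profile.
\begin{enumerate}
\item[(i)] If $\Omega$ is simply connected, then $T_G(\Omega)\ge \mathsf d(G)\,L(\Omega)^2$, with equality if and only if $\Omega$ is a disk.
\item[(ii)] For every $\Omega$ we have $T_G(\Omega)\ge \mathsf s(G)\,L(\Omega)^2$, and the constant $\mathsf s(G)$ is sharp.
\item[(iii)] For every $\Omega$ we have $T_G(\Omega)\ge 4\pi\,\mathsf d(G)\,|\Omega|$, with equality if and only if $\Omega$ is a disk.
\end{enumerate}
\end{thm}

By \eqref{polya}, the single profile $G(t)=\cos(\pi t)$ gives back \eqref{weinstock}, while $G(t)=1-2t$ gives back \eqref{hersch} and \eqref{kokarev}. Using all profiles, we reach all exponents. We write $\Disk$ for the unit disk and $\Sp^2$ for the round unit sphere.

\begin{cor}[Every exponent]\label{cor:q}
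Let $1\le q<\infty$.
\begin{enumerate}
\item[(i)] Every Riemannian two-sphere satisfies $|M|^{2/q}\Lambda_q(M)\le(4\pi)^{2/q}\Lambda_q(\Sp^2)$.
\item[(ii)] If $\Omega$ is simply connected, then $L(\Omega)^{2/q}\Lambda_q(\Omega)\le(2\pi)^{2/q}\Lambda_q(\Disk)$, with equality only for disks.
\item[(iii)] The supremum of $L(\Omega)^{2/q}\Lambda_q(\Omega)$ over all $\Omega$ equals $(4\pi)^{2/q}\Lambda_q(\Sp^2)$.
\item[(iv)] Among all $\Omega$ of given area, disks are the only maximizers of $\Lambda_q$.
\end{enumerate}
\end{cor}

For $q=1$ the constants in (ii) and (iii) are $2\pi^3/(7\zeta(3))$ and $4\pi/(2\log2-1)$, see Remark \ref{rem:q1}. Powers can also be replaced by arbitrary convex functions.

\begin{cor}[Convex functionals]\label{cor:Phi}
Let $\Phi:\R\to\R$ be convex. Among all Riemannian two-spheres, the round one minimizes
\[
\sup\left\{\frac1{|M|}\int_M\Phi(\varphi)\,dA\,:\ \int_M|\nabla\varphi|^2\,dA\le1,\ \int_M\varphi\,dA=0\right\}.
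\]
The corresponding quantity for $\Omega$, with averages taken on $\partial\Omega$, is at least the value for the round sphere. If $\Omega$ is simply connected, it is at least the value for the disk.
\end{cor}

For instance, $\Phi(t)=e^{4\pi t^2}$ shows that the round sphere has the smallest supremum in the Moser--Trudinger inequality.

To our knowledge, Corollary \ref{cor:q} was known only for $q=2$. The closest nonlinear results change the exponent of the gradient: Cianchi, Ferone, Nitsch and Trombetti \cite{CFNT} proved that balls minimize Poincar\'e trace constants in $BV$, and upper bounds for the $p$-Steklov eigenvalue of convex sets are given in \cite{WW}.

Our proofs use no M\"obius centering. For Theorem \ref{thm:sphere}, we join the round area form to the given one by an approximate geodesic of the metric of Mabuchi, Semmes and Donaldson \cite{Ma,Se,Do1}. We show that $T_G$ is convex along this path, up to an arbitrarily small error, and that its initial slope is non-negative. The scheme ``a critical point of a geodesically convex functional is a minimum'' is familiar in K\"ahler geometry, see \cite{Do1,Be}. The new point is the convexity of $T_G$. It comes from comparing the second variation along the path with the second variation under an area preserving flow. The latter has a sign at an optimal load, as in Arnold's stability theory \cite{AK}.

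The simply connected case is more elementary. We use conjugate functions, following Hersch, Payne and Schiffer \cite{HPS}, and average over translations of the load along the boundary. The estimate \eqref{mode} for a single Fourier mode is known from work on the Steklov zeta function \cite{Ed,JS}. The sharpness in Theorem \ref{thm:plane}(ii) adapts the homogenization idea of \cite{GL,GKL}.

We do not classify the equality cases in Theorem \ref{thm:sphere}, and we do not treat Euclidean sets of dimension larger than two. The convexity argument does extend to weights on spheres of every dimension, see Theorem \ref{thm:Sn}.

\subsection{Plan of the paper}
Section \ref{sec:2} contains the basic properties of $T_G$ and its link with Poincar\'e constants. In Section \ref{sec:3} we compute it for the disk and the round sphere. Section \ref{sec:4} proves the convexity property and Theorem \ref{thm:sphere}. Section \ref{sec:5} deals with planar sets and with the two corollaries. The perforated sets needed for sharpness are built in the Appendix.

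\section{Torsional rigidity with a prescribed profile}\label{sec:2}

\subsection{Notation}
We write $D_X(\varphi)=\int_X|\nabla\varphi|^2$ for the Dirichlet integral on $X$. We denote by $\mu_\Omega$ the normalized length measure on $\partial\Omega$. On the unit sphere $\Sp^n$, the standard measure is $dA$ and its normalization is $\mu_\circ$.

By an \emph{admissible pair} $(X,\mu)$ we mean either $(\Omega,\mu_\Omega)$, or $X=\Sp^n$ with a non-atomic probability measure $\mu$ such that the restriction of smooth functions extends to a compact operator $W^{1,2}(X)\to L^1(\mu)$. This compactness also holds in the first case, by the trace theorem.

For a real function $\varphi$ on a probability space, $\varphi^*=\varphi^*_\mu$ is the non-increasing function on $(0,1)$ with the same law as $\varphi$. No absolute value is taken. We denote by $\mathcal R_G(\mu)$ the set of functions with profile $G$. We use the following standard facts, see \cite{Ba,Bu,Ry}.
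\begin{enumerate}
\item[(R1)] $\|\varphi^*-\psi^*\|_{L^1(0,1)}\le\|\varphi-\psi\|_{L^1(\mu)}$.
\item[(R2)] If $g\in\mathcal R_G(\mu)$, then $\int g\,\varphi\,d\mu\le\int_0^1G\,\varphi^*\,dt$.
\item[(R3)] If $\mu$ is non-atomic, there is a measure preserving map $\kappa$ to $(0,1)$ with $\varphi=\varphi^*\circ\kappa$ almost everywhere. In particular, $g=G\circ\kappa$ gives equality in (R2).
\end{enumerate}
The integral $\int_0^1G\,\varphi^*\,dt$ does not change if a constant is added to $\varphi$. It is non-negative, by Chebyshev's inequality for monotone functions.

\subsection{First properties}
For an admissible pair we set
\[
\TT_G(X,\mu)=\sup\left\{\Big(\int g\,\varphi\,d\mu\Big)^2\,:\ g\in\mathcal R_G(\mu),\ D_X(\varphi)\le1\right\}.
\]
Then $T_G(\Omega)=L(\Omega)^2\,\TT_G(\Omega,\mu_\Omega)$, and $\TT_G(\Omega,\mu_\Omega)$ is invariant under dilations.

\begin{lem}\label{lem:basic}
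For every admissible pair and every profile,
\begin{equation}\label{primal}
\TT_G(X,\mu)=\max_{D_X(\varphi)\le1}\Big(\int_0^1G\,\varphi^*\,dt\Big)^2=\max_{\varphi\in W^{1,2}(X)}\left\{2\int_0^1G\,\varphi^*\,dt-D_X(\varphi)\right\}.
\end{equation}
Moreover, there are $g\in\mathcal R_G(\mu)$ and $u\in W^{1,2}(X)$ with the following properties:
\begin{enumerate}
\item[(a)] $D_X(u)=\TT_G(X,\mu)$, and $\int_X\langle\nabla u,\nabla\varphi\rangle=\int g\,\varphi\,d\mu$ for every $\varphi\in W^{1,2}(X)$;
\item[(b)] there is a non-decreasing $\beta:\R\to\R$ with $|\beta|\le\sup|G|$ such that $g=\beta(u)$ holds $\mu$-almost everywhere outside countably many level sets of $u$.
\end{enumerate}
We call $(g,u)$ an \emph{optimal pair}.
\end{lem}

\begin{proof}
In the definition of $\TT_G$ we may assume $\int g\,\varphi\,d\mu\ge0$, after changing the sign of $\varphi$. Hence (R2) and (R3) give the first identity, with a supremum in place of the maximum. The second follows by optimizing over positive multiples of $\varphi$. We may restrict to functions with mean zero on $X$. Then both suprema are attained, by the Poincar\'e inequality, the compactness of $W^{1,2}(X)\to L^1(\mu)$ and (R1).

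Let $u$ attain the last maximum. Write $u=u^*\circ\kappa$ as in (R3) and set $g=G\circ\kappa$. By (R2), the function $u$ also maximizes $\varphi\mapsto2\int g\,\varphi\,d\mu-D_X(\varphi)$, with the same maximal value. This gives (a). At most countably many level sets of $u$ have positive $\mu$-measure. Outside them, $\kappa(x)=\mu(\{u>u(x)\})$ for almost every $x$. Thus (b) holds with $\beta(s)=G(\mu(\{u>s\}))$.
\end{proof}

\subsection{Relation with Poincar\'e constants}
For $1\le q<\infty$ and a convex $\Phi:\R\to\R$, let
\begin{align*}
\mathcal C_q(X,\mu)&=\sup\Big\{\min_{c\in\R}\|\varphi-c\|^2_{L^q(\mu)}\,:\ \varphi\in W^{1,2}(X)\cap L^q(\mu),\ D_X(\varphi)\le1\Big\},\\
\mathcal M_\Phi(X,\mu)&=\sup\Big\{\int\Phi(\varphi)\,d\mu\,:\ D_X(\varphi)\le1,\ \int\varphi\,d\mu=0\Big\}.
\end{align*}
In particular, $1/\mathcal C_q(\Omega,\mu_\Omega)=L(\Omega)^{2/q}\Lambda_q(\Omega)$. We write $q'$ for the conjugate exponent of $q$.

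\begin{prop}\label{prop:transfer}
For every admissible pair,
\begin{equation}\label{Cq}
\mathcal C_q(X,\mu)=\sup\Big\{\TT_G(X,\mu)\,:\ G\text{ is a profile},\ \|G\|_{L^{q'}(0,1)}\le1\Big\}.
\end{equation}
If $\TT_G(X,\mu)\ge\TT_G(X_0,\mu_0)$ for every profile $G$, then the same inequality holds for every $\mathcal C_q$ and every $\mathcal M_\Phi$.
\end{prop}

\begin{proof}
H\"older's inequality gives $\int_0^1G\,\varphi^*\,dt\le\|G\|_{L^{q'}}\|\varphi-c\|_{L^q(\mu)}$ for every $c$. This proves ``$\ge$'' in \eqref{Cq}, since by truncation it suffices to consider bounded $\varphi$ in \eqref{primal}.

Conversely, let $\varphi\in L^q(\mu)$ be non-constant and let $c$ be an optimal constant. There is a non-increasing $H$ with
\begin{equation}\label{dualH}
\int_0^1H\,dt=0,\qquad\|H\|_{L^{q'}}=1,\qquad\int_0^1H\,\varphi^*\,dt=\|\varphi-c\|_{L^q(\mu)} .
\end{equation}
For $q>1$ it is a positive multiple of $|\varphi^*-c|^{q-2}(\varphi^*-c)$. For $q=1$ it is $\operatorname{sign}(1/2-t)$. Averaging $H$ on dyadic intervals gives profiles in the unit ball of $L^{q'}$ which converge to $H$ in $L^{q'}$. This proves \eqref{Cq}, and hence the claim on $\mathcal C_q$.

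Let $U$ be a competitor for $\mathcal M_\Phi(X_0,\mu_0)$. By truncating, subtracting the mean and using Fatou's lemma, we may assume that $U$ is bounded. Let $G$ be the function $\Phi'_+(U^*)$ minus its mean, where $\Phi'_+$ is the right derivative. There is a competitor $\varphi$ for $\mathcal M_\Phi(X,\mu)$ with $\int_0^1G\,\varphi^*\,dt\ge\int_0^1G\,U^*\,dt$. Indeed, if $G=0$ we take $\varphi=0$. Otherwise $G$ is a profile, and we use \eqref{primal} and the assumption. Both $\varphi^*$ and $U^*$ have mean zero, so convexity yields
\[
\int_0^1\big(\Phi(\varphi^*)-\Phi(U^*)\big)\,dt\ge\int_0^1\Phi'_+(U^*)\,(\varphi^*-U^*)\,dt=\int_0^1G\,(\varphi^*-U^*)\,dt\ge0 .\qedhere
\]
\end{proof}

\section{Exact values in two special cases}\label{sec:3}

Here we use the classical P\'olya--Szeg\H{o} principle in two forms. The Dirichlet integral does not increase under circular symmetrization on $\Disk$, nor under symmetric decreasing rearrangement on $\Sp^2$. See \cite{PS} and \cite[Chapter 7]{Ba}.

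\begin{lem}[Disk]\label{lem:disk}
For every profile, $\TT_G(\Disk,\mu_\Disk)=\mathsf d(G)$.
\end{lem}

\begin{proof}
Let $g(s)=G(|s|/\pi)$ for $|s|\le\pi$, so that $g=2\sum_{k\ge1}G_k\cos(ks)$. The circular symmetrization of a smooth function $\varphi$ has boundary values $\varphi^*(|s|/\pi)$. By \eqref{primal}, the load $g$ is therefore optimal. Its potential is
\[
u(re^{is})=\frac1\pi\sum_{k\ge1}\frac{G_k}{k}\,r^k\cos(ks),
\]
whose Dirichlet integral is $\mathsf d(G)$.
\end{proof}

\begin{lem}[Round sphere]\label{lem:round}
For every profile, $\TT_G(\Sp^2,\mu_\circ)=\mathsf s(G)$.
\end{lem}

\begin{proof}
The function $t=(1-x_3)/2$ is uniformly distributed on $(0,1)$, and $|\nabla t|^2=t(1-t)$. By symmetrization, it suffices to consider the load $G(t)$ and functions $\varphi=f(t)$. If $\Gamma(t)=\int_0^tG\,dr$, then
\[
\int_0^1G\,f\,dt=-\int_0^1\Gamma\,f'\,dt,\qquad D_{\Sp^2}(\varphi)=4\pi\int_0^1t\,(1-t)\,|f'|^2\,dt .
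\]
The Cauchy--Schwarz inequality gives the upper bound $\mathsf s(G)$. Equality holds when $f'$ is a multiple of the bounded function $\Gamma(t)/(t(1-t))$.
\end{proof}

\begin{rem}\label{rem:q1}
By \eqref{dualH}, we have $\mathcal C_1=\TT_G$ for $G(t)=\operatorname{sign}(1/2-t)$. For this profile,
\[
\mathsf d(G)=\frac4{\pi^3}\sum_{k\text{ odd}}\frac1{k^3}=\frac{7\,\zeta(3)}{2\pi^3},\qquad
\mathsf s(G)=\frac1{2\pi}\int_0^{1/2}\frac{t\,dt}{1-t}=\frac{2\log2-1}{4\pi}.
\]
\end{rem}

\section{Geometric estimates: spheres}\label{sec:4}

\subsection{Paths of area forms}
We rely on the following existence theorem of Chen and He \cite{CH}, for an equation introduced by Donaldson \cite{Do2}. On $\Sp^2$ it is also contained in the earlier work of Chen \cite{Ch} on K\"ahler metrics. Dots denote derivatives in $t$.

\begin{thm}[\cite{Ch,CH}]\label{thm:CH}
Let $X$ be a closed Riemannian manifold and let $\varepsilon>0$. Let $\phi_0,\phi_1\in C^\infty(X)$ satisfy $1+\Delta\phi_i>0$. Then there is $\phi\in C^\infty(X\times[0,1])$, equal to $\phi_0$ at $t=0$ and to $\phi_1$ at $t=1$, such that
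\[
1+\Delta\phi>0,\qquad(1+\Delta\phi)\,\ddot\phi-|\nabla\dot\phi|^2=\varepsilon .
\]
\end{thm}

Every smooth positive probability density on $\Sp^2$ has the form $(1+\Delta\phi)/(4\pi)$. We set $\psi=\phi/(4\pi)$ and rename $\varepsilon$. Thus, for every $\varepsilon>0$, any two such densities are joined by a smooth path of positive probability densities $\rho_t$ with
\begin{equation}\label{geodesic}
\dot\rho=\Delta\dot\psi,\qquad\ddot\psi=\frac{|\nabla\dot\psi|^2}{\rho}+\frac{\varepsilon}{\rho},\qquad\text{on }\Sp^2\times[0,1].
\end{equation}
We shall not need any estimate on this path that is uniform in $\varepsilon$.

\subsection{Transport of a load}
For $f\in L^2(\Sp^2)$ with zero integral, let
\[
\|f\|_*=\sup\Big\{\int f\,\varphi\,dA\,:\ D_{\Sp^2}(\varphi)\le1\Big\}.
\]
This norm comes from a scalar product, and $\langle f,h\rangle_*=\int u\,h\,dA$ if $-\Delta u=f$. For $\mu=\rho\,dA$ we have
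\begin{equation}\label{Tstar}
\TT_G(\Sp^2,\mu)=\max_{g\in\mathcal R_G(\mu)}\|g\,\rho\|_*^2 .
\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2$ vector fields onto gradients, and let $J$ be the rotation by $\pi/2$ in each tangent plane. There are no harmonic vector fields on $\Sp^2$, so every field is an orthogonal sum $\xi=\nabla a+J\nabla b$. It follows that
\begin{equation}\label{hodge}
\|\Pi\xi\|_{L^2}^2+\|\Pi J\xi\|_{L^2}^2=\|\xi\|_{L^2}^2 .
\end{equation}
For a vector field $Z$ we write $Zu=\langle Z,\nabla u\rangle$.

\begin{lem}\label{lem:expansion}
Let $f\in L^2(\Sp^2)$ have zero integral and let $-\Delta u=f$. Let $Z_\tau$ be a smooth time-dependent vector field, with flow $\Psi_\tau$ and $\Psi_0=\mathrm{id}$. Let $f_\tau\,dA$ be the image of $f\,dA$ under $\Psi_\tau$. Then, as $\tau\to0$,
\[
\|f_\tau\|_*^2=\|f\|_*^2+2\tau\int f\,Zu\,dA+\tau^2\,Q(Z)+o(\tau^2),
\]
where $Z$ and $\dot Z$ are evaluated at $\tau=0$ and
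\[
Q(Z)=\int f\,\big(Z(Zu)+\dot Zu\big)\,dA+\|\Pi(fZ)\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
We start from the identity
\[
\|f_\tau\|_*^2=\|f\|_*^2+2\int f\,(u\circ\Psi_\tau-u)\,dA+\|f_\tau-f\|_*^2 .
\]
Since $u\in W^{2,2}(\Sp^2)$, the curve $\tau\mapsto u\circ\Psi_\tau$ is of class $C^2$ with values in $L^2$. Its first two derivatives at $0$ are $Zu$ and $Z(Zu)+\dot Zu$. This accounts for the middle term. Next, for every smooth $\varphi$,
\[
\int(f_\tau-f)\,\varphi\,dA=\int_0^\tau\!\!\int f_r\,\langle Z_r,\nabla\varphi\rangle\,dA\,dr,
\qquad\text{so that}\qquad
\|f_\tau-f\|_*=\Big\|\Pi\int_0^\tau f_r\,Z_r\,dr\Big\|_{L^2}.
\]
The curve $r\mapsto f_rZ_r$ is continuous in $L^2$. Hence $\|f_\tau-f\|_*^2=\tau^2\,\|\Pi(fZ)\|^2_{L^2}+o(\tau^2)$.
\end{proof}

\subsection{Convexity}
The next result is the core of the paper.

\begin{prop}\label{prop:convex}
Let $(\rho,\psi)$ solve \eqref{geodesic}, and let $\mu_t=\rho_t\,dA$. For a profile $G$, set $K=4\pi\sup|G|^2$ and $F(t)=\TT_G(\Sp^2,\mu_t)$. Then the function
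\[
t\mapsto F(t)+K\,\varepsilon\,t^2
\]
is continuous and convex on $[0,1]$.
\end{prop}

\begin{proof}
Consider the smooth vector field
\[
V_t=-\frac{\nabla\dot\psi_t}{\rho_t}.
\]
By \eqref{geodesic} we have $\dot\rho+\dv(\rho V)=0$. Thus the flow of $V$ from time $t_0$ to time $t$ sends $\mu_{t_0}$ to $\mu_t$, and it induces a bijection between $\mathcal R_G(\mu_{t_0})$ and $\mathcal R_G(\mu_t)$. It changes Dirichlet integrals by a factor $1+O(|t-t_0|)$. Therefore $F$ is continuous.

Fix $t_0\in(0,1)$. From now on $\rho$, $\psi$, $V$ and their derivatives are evaluated at $t_0$. Let $(g,u)$ be an optimal pair for $\mu_{t_0}$ and set $f=g\rho$. Then $-\Delta u=f$ and $\|f\|_*^2=F(t_0)$.

\smallskip\noindent
\emph{Step 1: two ways of moving the load.} We first transport $f$ by the flow of $V_{t_0+\tau}$. The result is a competitor in \eqref{Tstar} for $\mu_{t_0+\tau}$. Hence Lemma \ref{lem:expansion} gives
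\begin{equation}\label{lowerF}
F(t_0+\tau)\ge F(t_0)+2\tau\int f\,Vu\,dA+\tau^2\,Q(V)+o(\tau^2).
\end{equation}
Next we transport $f$ by the flow of the autonomous field $W=JV_{t_0}$. We have $\dv(\rho W)=-\dv(J\nabla\dot\psi)=0$, so this flow preserves $\mu_{t_0}$. It produces competitors for $F(t_0)$ itself, for both signs of $\tau$. Since $g$ is optimal, Lemma \ref{lem:expansion} forces
\begin{equation}\label{QW}
Q(W)\le0 .
\end{equation}

\smallskip\noindent
\emph{Step 2: the sum of the second variations.} We claim that
\begin{equation}\label{sum}
Q(V)+Q(W)=-\int g\,\Big\langle\nabla u,\nabla\frac{\varepsilon}{\rho}\Big\rangle\,dA .
\end{equation}
From $\dv(\rho V)=-\dot\rho$ and $\dv(\rho W)=0$ we get
\[
\rho\,V(Vu)=\dv\big(\rho\,(Vu)\,V\big)+\dot\rho\,Vu,\qquad
\rho\,W(Wu)=\dv\big(\rho\,(Wu)\,W\big).
\]
The fields $V$ and $W$ are orthogonal and have the same length, so $(Vu)\,V+(Wu)\,W=|V|^2\,\nabla u$. Differentiating $\rho V=-\nabla\dot\psi$ in time gives $\dot\rho\,V+\rho\,\dot V=-\nabla\ddot\psi$. Therefore
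\begin{align*}
\rho\,\big(V(Vu)+W(Wu)+\dot Vu\big)
&=\dv\big(\rho\,|V|^2\,\nabla u\big)-\langle\nabla\ddot\psi,\nabla u\rangle\\
&=\rho\,|V|^2\,\Delta u-\Big\langle\nabla\frac\varepsilon\rho,\nabla u\Big\rangle ,
\end{align*}
where we used \eqref{geodesic} in the form $\ddot\psi=\rho\,|V|^2+\varepsilon/\rho$. These identities hold in $L^2$, because $u\in W^{2,2}$. We multiply by $g$, integrate, and use $\Delta u=-f$:
\[
\int f\,\big(V(Vu)+W(Wu)+\dot Vu\big)\,dA=-\int f^2\,|V|^2\,dA-\int g\,\Big\langle\nabla u,\nabla\frac\varepsilon\rho\Big\rangle\,dA .
\]
On the other hand, \eqref{hodge} with $\xi=fV$ gives
\[
\|\Pi(fV)\|_{L^2}^2+\|\Pi(fW)\|_{L^2}^2=\int f^2\,|V|^2\,dA .
\]
Adding the last two identities proves \eqref{sum}.

\smallskip\noindent
\emph{Step 3: the error term.} Let $\beta$ be given by Lemma \ref{lem:basic}(b), and let $\beta_j$ be its mollifications. They are smooth, non-decreasing and bounded by $\sup|G|$, and they converge to $\beta$ outside a countable set. The gradient of $u$ vanishes almost everywhere on each level set of $u$. Hence $\beta_j(u)\nabla u\to g\,\nabla u$ in $L^2$. Integrating by parts,
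\[
-\int\beta_j(u)\,\Big\langle\nabla u,\nabla\frac\varepsilon\rho\Big\rangle\,dA
=\int\frac\varepsilon\rho\,\beta_j'(u)\,|\nabla u|^2\,dA-\varepsilon\int\beta_j(u)\,g\,dA\ge-K\varepsilon .
\]
Letting $j\to\infty$ and using \eqref{QW} and \eqref{sum}, we conclude that $Q(V)\ge-K\varepsilon$.

By \eqref{lowerF}, the continuous function $\widetilde F(t)=F(t)+K\varepsilon t^2$ satisfies
\[
\liminf_{\tau\to0}\frac{\widetilde F(t_0+\tau)+\widetilde F(t_0-\tau)-2\widetilde F(t_0)}{\tau^2}\ge0,\qquad\text{for every }t_0\in(0,1).
\]
Thus, for $\eta>0$, the difference between $\widetilde F(t)+\eta t^2$ and an affine function has no interior local maximum. So $\widetilde F(t)+\eta t^2$ is convex, and we let $\eta\to0$.
\end{proof}

\subsection{Optimality of the round sphere}

\begin{thm}\label{thm:weights}
Let $\mu$ be a probability measure on $\Sp^2$ with a smooth positive density. Then $\TT_G(\Sp^2,\mu)\ge\TT_G(\Sp^2,\mu_\circ)$ for every profile $G$.
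\end{thm}

\begin{proof}
Fix $\varepsilon>0$ and join $\mu_0=\mu_\circ$ to $\mu_1=\mu$ by a solution of \eqref{geodesic}. We keep the notation of the previous proof. Let $(g,u)$ be an optimal pair for $\mu_\circ$. For every rotation $O\in SO(3)$, the pair $(g\circ O,u\circ O)$ is optimal as well. Transporting it by the flow of $V$, we obtain as in \eqref{lowerF}
\[
\liminf_{\tau\to0^+}\frac{F(\tau)-F(0)}\tau\ge2\int\big\langle V_0,(g\circ O)\,\nabla(u\circ O)\big\rangle\,d\mu_\circ .
\]
We average this inequality over $O$ with respect to Haar measure. The average of $(g\circ O)\,\nabla(u\circ O)$ is a rotation invariant vector field on $\Sp^2$, so it vanishes. Hence the convex function $F(t)+K\varepsilon t^2$ has non-negative right derivative at $0$. It follows that $F(1)+K\varepsilon\ge F(0)$. The numbers $F(0)$, $F(1)$ and $K$ do not depend on $\varepsilon$, and we let $\varepsilon\to0$.
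\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By uniformization, there is a conformal diffeomorphism from $M$ to $\Sp^2$. It preserves the Dirichlet integral and sends the normalized area of $M$ to a measure $\mu$ with a smooth positive density. Thus $T_G(M)=|M|^2\,\TT_G(\Sp^2,\mu)$. We conclude by Theorem \ref{thm:weights} and Lemma \ref{lem:round}.
\end{proof}

\subsection{Higher dimensional spheres}
The following extension is not used later. For the corresponding eigenvalue problem, see \cite{KS}.

\begin{thm}\label{thm:Sn}
Theorem \ref{thm:weights} holds on $\Sp^n$ for every $n\ge2$.
\end{thm}

\begin{proof}
We only need a substitute for $J$. For each triple $\alpha=(a<b<c)$ in $\{1,\dots,n+1\}$, define an endomorphism $J_\alpha$ of $T_x\Sp^n$ by
\[
\langle J_\alpha\xi,\eta\rangle=\langle x\wedge\xi\wedge\eta,\ e_a\wedge e_b\wedge e_c\rangle .
\]
Then $\sum_\alpha\langle J_\alpha\xi,\eta\rangle^2=|\xi|^2|\eta|^2-\langle\xi,\eta\rangle^2$, that is,
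\begin{equation}\label{frame}
\xi\otimes\xi+\sum_\alpha J_\alpha\xi\otimes J_\alpha\xi=|\xi|^2\,\mathrm{Id}.
\end{equation}
The operators $R_{ab}=x_a\partial_b-x_b\partial_a$ are skew-adjoint on $\Sp^n$. Testing against a gradient, we find
\[
-\dv(J_\alpha\xi)=R_{bc}\,\xi_a+R_{ca}\,\xi_b+R_{ab}\,\xi_c=(x\wedge d\xi)_{abc}.
\]
In particular, $\dv(J_\alpha\nabla v)=0$ for every $v$, and $\sum_\alpha|\dv(J_\alpha\xi)|^2=|d\xi|^2$.

The divergence-free fields on $\Sp^n$ are the orthogonal sum of spaces $E_k$, $k\ge1$. The Cartesian components of $\xi\in E_k$ are spherical harmonics of degree $k$, and $\|d\xi\|_{L^2}^2=(k+1)(k+n-2)\|\xi\|_{L^2}^2$, see \cite{IT}. For such a field, $\dv(J_\alpha\xi)$ is a spherical harmonic of degree $k$. Therefore
\[
\sum_\alpha\|\Pi J_\alpha\xi\|_{L^2}^2=\frac{(k+1)(k+n-2)}{k\,(k+n-1)}\,\|\xi\|_{L^2}^2\ge\|\xi\|_{L^2}^2 .
\]
Different degrees give orthogonal contributions, and $\Pi J_\alpha$ vanishes on gradients. Thus every $L^2$ field satisfies
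\begin{equation}\label{hodgen}
\|\Pi\xi\|_{L^2}^2+\sum_\alpha\|\Pi J_\alpha\xi\|_{L^2}^2\ge\|\xi\|_{L^2}^2 .
\end{equation}
We now repeat the proof of Proposition \ref{prop:convex}, with $|\Sp^n|$ in place of $4\pi$ and the fields $W_\alpha=J_\alpha V_{t_0}$ in place of $W$. Each of them satisfies \eqref{QW}. By \eqref{frame} and \eqref{hodgen}, Step 2 shows that $Q(V)+\sum_\alpha Q(W_\alpha)$ is at least the right-hand side of \eqref{sum}. Step 3 and the averaging over rotations are unchanged.
\end{proof}

\section{Geometric estimates: planar sets}\label{sec:5}

\subsection{Simply connected sets}
We prove Theorem \ref{thm:plane}(i) with a remainder term. Let $\Omega$ be simply connected and dilate it so that $L(\Omega)=2\pi$. Let $\gamma(s)$ be a positively oriented arclength parametrization of $\partial\Omega$. We identify functions on $\partial\Omega$ with $2\pi$-periodic functions of $s$. For $k\in\mathbb Z$, let $h_k\in W^{1,2}(\Omega;\mathbb C)$ be the harmonic extension of $e^{iks}$.

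\begin{prop}\label{prop:simply}
For every profile $G$,
\begin{equation}\label{remainder}
\TT_G(\Omega,\mu_\Omega)\ge\mathsf d(G)+\frac{2\,G_1^2}{\pi^2}\int_\Omega|\partial_{\bar z}h_1|^2\,dx .
\end{equation}
Moreover $G_1>0$, and the last integral vanishes only if $\Omega$ is a disk.
\end{prop}

\begin{proof}
If $v\in W^{1,2}(\Omega)$ has a Lipschitz trace $P$, then
\begin{equation}\label{jacobian}
\int_\Omega(\partial_1\varphi\,\partial_2v-\partial_2\varphi\,\partial_1v)\,dx=\int_0^{2\pi}\varphi\,P'\,ds,\qquad\text{for every }\varphi\in W^{1,2}(\Omega).
\end{equation}
For smooth $\varphi$, this follows from the divergence theorem and an integration by parts along $\partial\Omega$. The general case follows by density.

Let $k\ge1$ and write $h_k=a+ib$. We have $4|\partial_{\bar z}h_k|^2=|\nabla h_k|^2-2(\partial_1a\,\partial_2b-\partial_2a\,\partial_1b)$. So \eqref{jacobian} gives
\begin{equation}\label{mode}
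D_\Omega(h_{-k})=D_\Omega(h_k)=2\pi k+4\int_\Omega|\partial_{\bar z}h_k|^2\,dx .
\end{equation}

Let $g(s)=G(|s|/\pi)$ for $|s|\le\pi$, extended periodically. Its primitive with mean zero is the Lipschitz function
\[
P(s)=\sum_{k\ne0}\frac{G_{|k|}}{ik}\,e^{iks}.
\]
For $\theta\in[0,2\pi]$, let $v_\theta$ be the harmonic extension of $P(\cdot+\theta)$. Since $\Omega$ is simply connected, there is $u_\theta\in W^{1,2}(\Omega)$ with $\nabla u_\theta=(\partial_2v_\theta,-\partial_1v_\theta)$. By \eqref{jacobian},
\[
\int_0^{2\pi}u_\theta(s)\,g(s+\theta)\,ds=D_\Omega(v_\theta)=D_\Omega(u_\theta).
\]
The load $g(\cdot+\theta)$ has profile $G$. Therefore
\[
\TT_G(\Omega,\mu_\Omega)\ge\frac{D_\Omega(v_\theta)}{4\pi^2},\qquad\text{for every }\theta .
\]
Harmonic extension is a bounded operator from $W^{1,2}(\partial\Omega)$ to $W^{1,2}(\Omega)$. Hence $\theta\mapsto v_\theta$ is a continuous curve in $W^{1,2}(\Omega)$, and its Fourier coefficients are $G_{|k|}\,h_k/(ik)$. Averaging in $\theta$ and using Parseval's identity, we get
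\[
\TT_G(\Omega,\mu_\Omega)\ge\frac1{2\pi^2}\sum_{k\ge1}\frac{G_k^2}{k^2}\,D_\Omega(h_k).
\]
Together with \eqref{mode}, this proves \eqref{remainder}.

Since $G$ is non-increasing and not constant, $G_1=\int_0^1(G(t)-G(1/2))\cos(\pi t)\,dt>0$.

Finally, suppose that $h_1$ is holomorphic. It is continuous on $\overline\Omega$ and maps $\partial\Omega$ homeomorphically onto $\partial\Disk$. So it is a conformal map onto $\Disk$. Its inverse $f$ satisfies $f(e^{is})=\gamma(s)$, and hence $|f'|=1$ almost everywhere on $\partial\Disk$. A Lipschitz domain is chord-arc, and therefore a Smirnov domain. This means that $\log|f'|$ is the Poisson integral of its boundary values, see \cite[Chapters 6 and 7]{Po}. Thus $|f'|\equiv1$, the map $f$ is affine, and $\Omega$ is a disk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}, parts {\rm(i)} and {\rm(iii)}]
Part (i) follows from Proposition \ref{prop:simply} and Lemma \ref{lem:disk}.

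For (iii), let $\widetilde\Omega$ be the simply connected set obtained by filling the holes of $\Omega$. Let $(g,u)$ be an optimal pair for $\widetilde\Omega$. If there are holes, we extend $g$ to $\partial\Omega\setminus\partial\widetilde\Omega$ by applying (R3) to the trace of $u$ on that set. The extension has profile $G$ there, and its integral against $u$ is non-negative. The resulting load has profile $G$ on the whole of $\partial\Omega$. Since $D_\Omega(u)\le D_{\widetilde\Omega}(u)$, part (i) and the isoperimetric inequality give
\[
T_G(\Omega)\ge T_G(\widetilde\Omega)\ge\mathsf d(G)\,L(\widetilde\Omega)^2\ge4\pi\,\mathsf d(G)\,|\widetilde\Omega|\ge4\pi\,\mathsf d(G)\,|\Omega| .
\]
Equality holds throughout exactly when $\widetilde\Omega$ is a disk and there are no holes.
\end{proof}

\subsection{Arbitrary topology: lower bound}
We identify $\R^2\cup\{\infty\}$ with $\Sp^2$ by stereographic projection, which preserves the Dirichlet integral. The measure $\mu_\Omega$ is still defined by Euclidean length.

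\begin{prop}\label{prop:any}
For every $\Omega$ and every profile $G$, we have $\TT_G(\Omega,\mu_\Omega)\ge\mathsf s(G)$.
\end{prop}

\begin{proof}
Set $\mu=\mu_\Omega$. The pair $(\Sp^2,\mu)$ is admissible, by the trace theorem. Restricting test functions to $\Omega$ gives $\TT_G(\Omega,\mu)\ge\TT_G(\Sp^2,\mu)$.

We now regularize $\mu$. For $O\in SO(3)$, let
\[
\omega(O)=\sup\Big\{\int|\varphi\circ O-\varphi|\,d\mu\,:\ \varphi\in C^\infty(\Sp^2),\ D_{\Sp^2}(\varphi)\le1\Big\}.
\]
This function is bounded, and it tends to $0$ as $O\to\mathrm{Id}$. Indeed, if $O_j\to\mathrm{Id}$ and $D_{\Sp^2}(\varphi_j)\le1$, then $\varphi_j\circ O_j-\varphi_j$ tends to zero weakly in $W^{1,2}(\Sp^2)$, and hence strongly in $L^1(\mu)$.

Let $k_j$ be smooth positive probability densities on $SO(3)$ which concentrate at the identity. Let $\mu_j$ be the image of $\mu\otimes k_j\,dO$ under $(x,O)\mapsto Ox$. Then $\mu_j$ has a smooth positive density. On the product space, the functions $\varphi(Ox)$ and $\varphi(x)$ have rearrangements $\varphi^*_{\mu_j}$ and $\varphi^*_\mu$. By (R1), for smooth $\varphi$ with $D_{\Sp^2}(\varphi)\le1$,
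\[
\|\varphi^*_{\mu_j}-\varphi^*_\mu\|_{L^1(0,1)}\le\int\omega\,k_j\,dO .
\]
The right-hand side does not depend on $\varphi$ and tends to zero. By \eqref{primal}, it follows that $\TT_G(\Sp^2,\mu_j)\to\TT_G(\Sp^2,\mu)$. We conclude by Theorem \ref{thm:weights} and Lemma \ref{lem:round}.
\end{proof}

\subsection{Arbitrary topology: sharpness}
The next result completes the proof of Theorem \ref{thm:plane}(ii).

\begin{prop}\label{prop:sharp}
There is a sequence of sets $\Omega_j$ such that, for every profile $G$ and every $1\le q<\infty$,
\[
\lim_{j\to\infty}\TT_G(\Omega_j,\mu_{\Omega_j})=\mathsf s(G),\qquad
\lim_{j\to\infty}\mathcal C_q(\Omega_j,\mu_{\Omega_j})=\mathcal C_q(\Sp^2,\mu_\circ).
\]
\end{prop}

\begin{proof}
We take the sets of Lemma \ref{lem:holes} below and write $\mu_j=\mu_{\Omega_j}$. By Propositions \ref{prop:any} and \ref{prop:transfer}, only the upper limits have to be estimated.

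Let $\varphi_j\in W^{1,2}(\Omega_j)$ satisfy $D_{\Omega_j}(\varphi_j)\le1$. We extend these functions to $\Sp^2$ by Lemma \ref{lem:holes}(b) and subtract their means. Along a subsequence they converge to some $\varphi$, weakly in $W^{1,2}(\Sp^2)$ and strongly in every $L^p(\Sp^2)$ with $p<\infty$. By Lemma \ref{lem:holes}(a), the fields $\mathbf 1_{\Omega_j}\nabla\varphi_j$ also converge weakly to $\nabla\varphi$. Hence $D_{\Sp^2}(\varphi)\le1$.

Let $h:\R\to\R$ be locally Lipschitz, with a derivative of polynomial growth. Then $h(\varphi_j)$ is bounded in $W^{1,1}(\Sp^2)$ and converges to $h(\varphi)$ in $L^1(\Sp^2)$. By Lemma \ref{lem:holes}(c),
\[
\lim_{j\to\infty}\int h(\varphi_j)\,d\mu_j=\int h(\varphi)\,d\mu_\circ .
\]
Thus the law of $\varphi_j$ under $\mu_j$ converges to the law of $\varphi$ under $\mu_\circ$, together with all absolute moments. Consequently $(\varphi_j)^*_{\mu_j}\to\varphi^*_{\mu_\circ}$ almost everywhere, and in $L^q(0,1)$ for every $q<\infty$. It follows that
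\[
\int_0^1G\,(\varphi_j)^*_{\mu_j}\,dt\to\int_0^1G\,\varphi^*_{\mu_\circ}\,dt,\qquad
\min_c\|\varphi_j-c\|_{L^q(\mu_j)}\to\min_c\|\varphi-c\|_{L^q(\mu_\circ)} .
\]
It remains to apply this to almost optimal functions $\varphi_j$, along a subsequence which realizes the upper limit.
\end{proof}

\subsection{Proof of the corollaries}
Corollary \ref{cor:Phi} follows from Theorems \ref{thm:sphere} and \ref{thm:plane}, by Proposition \ref{prop:transfer}. The same holds for the inequalities in parts (i), (ii) and (iii) of Corollary \ref{cor:q}. The bound in (iii) is sharp by Proposition \ref{prop:sharp}.

We turn to the equality case in (ii). Since the trace embedding into $L^q(\partial\Disk)$ is compact, $\mathcal C_q(\Disk,\mu_\Disk)$ is attained by some $\varphi$. Let $H$ be associated with $\varphi$ as in \eqref{dualH}, and let $G^j$ be its dyadic averages. Then $\mathsf d(G^j)\to\mathcal C_q(\Disk,\mu_\Disk)$. The first cosine coefficients of $G^j$ converge to $H_1=\int_0^1H(t)\cos(\pi t)\,dt>0$. For $L(\Omega)=2\pi$, formulas \eqref{Cq} and \eqref{remainder} therefore give
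\[
\mathcal C_q(\Omega,\mu_\Omega)\ge\mathcal C_q(\Disk,\mu_\Disk)+\frac{2\,H_1^2}{\pi^2}\int_\Omega|\partial_{\bar z}h_1|^2\,dx .
\]
By Proposition \ref{prop:simply}, the last term is positive unless $\Omega$ is a disk.

For (iv), let $\widetilde\Omega$ be obtained by filling the holes of $\Omega$. Since $\partial\widetilde\Omega\subset\partial\Omega$, restricting test functions gives $\Lambda_q(\Omega)\le\Lambda_q(\widetilde\Omega)$. By (ii) and the isoperimetric inequality,
\[
\Lambda_q(\Omega)\le\Big(\frac{2\pi}{L(\widetilde\Omega)}\Big)^{2/q}\Lambda_q(\Disk)\le\Big(\frac{\pi}{|\Omega|}\Big)^{1/q}\Lambda_q(\Disk).
\]
The right-hand side is the value for the disk of area $|\Omega|$. The last inequality is strict unless $\Omega$ is a disk. \qed

\appendix

\section{Perforated squares}

\begin{lem}\label{lem:holes}
There are bounded connected Lipschitz open sets $\Omega_j\subset\R^2\subset\Sp^2$, a constant $C$ and numbers $\eta_j\to0$ such that:
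\begin{enumerate}
\item[(a)] $\mu_\circ(\Sp^2\setminus\Omega_j)\to0$;
\item[(b)] every $\varphi\in W^{1,2}(\Omega_j)$ has an extension in $W^{1,2}(\Sp^2)$ whose Dirichlet integral is at most $C\,D_{\Omega_j}(\varphi)$;
\item[(c)] $\big|\int f\,d\mu_{\Omega_j}-\int f\,d\mu_\circ\big|\le\eta_j\,\|f\|_{W^{1,1}(\Sp^2)}$ for every $f\in W^{1,1}(\Sp^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the plane, $\mu_\circ$ has density $w(x)=\pi^{-1}(1+|x|^2)^{-2}$. Let $S=(-j,j)^2$, and let $\ell\le1/16$ be the reciprocal of an integer, to be chosen depending on $j$. Divide $S$ into squares $S_i$ of side $\ell$ and center $x_i$. Set
\[
m_i=\int_{S_i}w\,dx,\qquad r_i=\frac{m_i}{\sqrt\ell},\qquad\Omega_j=S\setminus\bigcup_i\overline{B_{r_i}(x_i)} .
\]
Since $m_i\le\ell^2/\pi$, we have $2r_i<\ell/2$. The holes have total Euclidean area $\pi\sum_im_i^2/\ell\le\ell$. This gives (a), provided that $\ell\to0$ as $j\to\infty$.

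To prove (b), we first extend $\varphi$ into each hole from the annulus $r_i<|x-x_i|<2r_i$. These annuli are disjoint and have the same shape. We then extend from $S$ to the plane, so that the result is constant outside $2S$. In both steps we subtract the mean, apply a fixed rescaled extension operator, and add the mean back. The Poincar\'e inequality and the scale invariance of the Dirichlet integral give (b) with an absolute constant.

For (c), we may assume that $f$ is smooth. Let $a_i(r)$ be the mean of $f$ on $\partial B_r(x_i)$. Integration along rays gives
\[
|a_i(r_i)-a_i(\ell/2)|\le\frac1{2\pi r_i}\int_{S_i}|\nabla f|\,dx .
\]
The ratio $\max_{S_i}w/\min_{S_i}w$ is bounded by an absolute constant. Hence the rescaled trace and Poincar\'e inequalities give
\[
\Big|a_i(\ell/2)-\frac1{m_i}\int_{S_i}f\,w\,dx\Big|\le\frac C\ell\int_{S_i}|\nabla f|\,dx .
\]
We multiply both estimates by $m_i$ and sum over $i$. We also observe that
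\[
\frac{\sqrt\ell}{2\pi}\int_{\partial\Omega_j}f\,d\Hone=\sum_im_i\,a_i(r_i)+\frac{\sqrt\ell}{2\pi}\int_{\partial S}f\,d\Hone .
\]
Using the trace inequality on $S$, we arrive at
\[
\Big|\frac{\sqrt\ell}{2\pi}\int_{\partial\Omega_j}f\,d\Hone-\int_Sf\,d\mu_\circ\Big|\le C_j\,\sqrt\ell\ \|f\|_{W^{1,1}(\Sp^2)},
\]
where $C_j$ does not depend on $\ell$. We choose $\ell\le1/j$ so small that $C_j\sqrt\ell\le1/j$. The Sobolev embedding $W^{1,1}(\Sp^2)\hookrightarrow L^2(\Sp^2)$ gives
\[
\int_{\Sp^2\setminus S}|f|\,d\mu_\circ\le C\,\mu_\circ(\Sp^2\setminus S)^{1/2}\,\|f\|_{W^{1,1}(\Sp^2)} .
\]
Thus (c) holds with the measure $\frac{\sqrt\ell}{2\pi}\,\Hone|_{\partial\Omega_j}$ in place of $\mu_{\Omega_j}$. Taking $f=1$ shows that the mass of this measure tends to $1$, and (c) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} V. I. Arnold, B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

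\bibitem{Ba} A. Baernstein II, \emph{Symmetrization in Analysis}, Cambridge University Press, 2019.

\bibitem{Be} B. Berndtsson, A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry, Invent. Math. \textbf{200} (2015), 149--200.

\bibitem{BGI} L. Brasco, M. d. M. Gonz\'alez, M. Ispizua, A Steklov version of the torsional rigidity, arXiv:2207.04816.

\bibitem{Br} F. Brock, An isoperimetric inequality for eigenvalues of the Stekloff problem, Z. Angew. Math. Mech. \textbf{81} (2001), 69--71.

\bibitem{BFNT} D. Bucur, V. Ferone, C. Nitsch, C. Trombetti, Weinstock inequality in higher dimensions, J. Differential Geom. \textbf{118} (2021), 1--21.

\bibitem{Bu} G. R. Burton, Rearrangements of functions, maximization of convex functionals, and vortex rings, Math. Ann. \textbf{276} (1987), 225--253.

\bibitem{Ch} X. Chen, The space of K\"ahler metrics, J. Differential Geom. \textbf{56} (2000), 189--234.

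\bibitem{CH} X. Chen, W. He, The space of volume forms, Int. Math. Res. Not. (2011), no. 5, 967--1009.

\bibitem{CZ} Z. Cheng, Y. Zhang, The polygonal Weinstock inequality and quantitative stability, arXiv:2611.32028.

\bibitem{CFNT} A. Cianchi, V. Ferone, C. Nitsch, C. Trombetti, Balls minimize trace constants in $BV$, J. Reine Angew. Math. \textbf{725} (2017), 41--61.

\bibitem{Ci} S. Cito, Optimality and stability of the radial shapes for the Sobolev trace constant, arXiv:2504.21607.

\bibitem{CGGS} B. Colbois, A. Girouard, C. Gordon, D. Sher, Some recent developments on the Steklov eigenvalue problem, Rev. Mat. Complut. \textbf{37} (2024), 1--161.

\bibitem{DSZ} G. Dai, Y. Sun, Y. Zhang, The sharp planar threshold in Bareket's conjecture, arXiv:2612.09325.

\bibitem{Do1} S. K. Donaldson, Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics, Amer. Math. Soc. Transl. Ser. 2 \textbf{196} (1999), 13--33.

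\bibitem{Do2} S. K. Donaldson, Nahm's equations and free-boundary problems, in \emph{The Many Facets of Geometry}, Oxford University Press, 2010, 71--91.

\bibitem{Ed} J. Edward, An inequality for Steklov eigenvalues for planar domains, Z. Angew. Math. Phys. \textbf{45} (1994), 493--496.

\bibitem{GKL} A. Girouard, M. Karpukhin, J. Lagac\'e, Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems, Geom. Funct. Anal. \textbf{31} (2021), 513--561.

\bibitem{GL} A. Girouard, J. Lagac\'e, Large Steklov eigenvalues via homogenisation on manifolds, Invent. Math. \textbf{226} (2021), 1011--1056.

\bibitem{He} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{HPS} J. Hersch, L. E. Payne, M. M. Schiffer, Some inequalities for Stekloff eigenvalues, Arch. Rational Mech. Anal. \textbf{57} (1975), 99--114.

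\bibitem{IT} A. Ikeda, Y. Taniguchi, Spectra and eigenforms of the Laplacian on $S^n$ and $P^n(\mathbb C)$, Osaka J. Math. \textbf{15} (1978), 515--546.

\bibitem{JS} A. Jollivet, V. Sharafutdinov, An inequality for the Steklov spectral zeta function of a planar domain, J. Spectr. Theory \textbf{8} (2018), 271--296.

\bibitem{KS} M. Karpukhin, D. Stern, Existence of harmonic maps and eigenvalue optimization in higher dimensions, Invent. Math. \textbf{236} (2024), 713--778.

\bibitem{Ko} G. Kokarev, Variational aspects of Laplace eigenvalues on Riemannian surfaces, Adv. Math. \textbf{258} (2014), 191--239.

\bibitem{Ma} T. Mabuchi, Some symplectic geometry on compact K\"ahler manifolds. I, Osaka J. Math. \textbf{24} (1987), 227--252.

\bibitem{PS} G. P\'olya, G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

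\bibitem{Ry} J. V. Ryff, Measure preserving transformations and rearrangements, J. Math. Anal. Appl. \textbf{31} (1970), 449--458.

\bibitem{Se} S. Semmes, Complex Monge--Amp\`ere and symplectic manifolds, Amer. J. Math. \textbf{114} (1992), 495--550.

\bibitem{Vi} D. Vinokurov, Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains, arXiv:2604.03418.

\bibitem{WW} L. Wang, T. Wang, Upper bound for the first $p$-Steklov eigenvalue in $\R^n$, arXiv:2607.20865.

\bibitem{We} R. Weinstock, Inequalities for a classical eigenvalue problem, J. Rational Mech. Anal. \textbf{3} (1954), 745--753.

\bibitem{Zh} L. Zhao, An isoperimetric inequality for the first Robin eigenvalue with a negative boundary parameter, arXiv:2612.01460.

\end{thebibliography}

\end{document}
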